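\documentclass{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hol}{\mathfrak{hol}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}

\title{Generic Regularity of Instantons\\ with Arbitrary Structure Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
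\maketitle

\begin{abstract}
Let $G$ be a compact Lie group. We first prove that, for a generic metric on a closed oriented $4$-manifold, every anti-self-dual $G$-connection with full holonomy is regular. This extends the generic metrics theorem of Freed and Uhlenbeck to all compact groups. Then we prove the same for $\Spin(7)$-instantons and a generic $\Spin(7)$-structure and, if $G$ is semisimple, for $G_2$-instantons and a generic coclosed $G_2$-structure. We further prove that all irreducible $\SU(3)$-instantons on a simply connected $4$-manifold are regular for a generic metric.
\end{abstract}

\section{Introduction}

Instantons are connections whose curvature lies in a distinguished subbundle of the $2$-forms. The subbundle comes from a Riemannian metric in dimension~$4$, from a $G_2$-structure in dimension~$7$, and from a $\Spin(7)$-structure in dimension~$8$. Section~\ref{sec:prelim} has the definitions. An instanton is called regular if its deformations have no obstruction space. Invariants built from moduli spaces of instantons require this property.

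Freed and Uhlenbeck \cite{FU84} proved that irreducible $\SU(2)$-instantons on a simply connected $4$-manifold are regular for a generic metric; see also \cite[Section~4.3]{DK90}. Their argument uses that the Lie algebra is $3$-dimensional, and it has remained open whether a generic metric suffices for groups of higher rank. Kronheimer \cite{Kro05} constructed his higher-rank invariants by adding holonomy perturbations to the equation instead.

The same question arises in the programme of Donaldson, Thomas, and Segal \cite{DT98,DS11}, where one wants to count $G_2$-instantons for a generic closed $4$-form. In dimension~$8$, Mu\~noz and Shahbazi \cite{MS20} obtained regularity by perturbing the equation. For calibrated submanifolds, by contrast, a generic choice of the ambient structure is known to be enough. This is due to Gayet \cite{Gay14} for associative submanifolds and to Ohst \cite{Ohs14} for Cayley submanifolds.

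In this article, we show that a generic structure is enough for instantons too. We say that a $G$-connection has \emph{full holonomy} if the Lie algebra of its holonomy group is the Lie algebra~$\g$ of~$G$. We know of no earlier proof of the theorems below for general~$G$.

One would like to argue pointwise, as Freed and Uhlenbeck do. In dimension~$4$, an obstruction that survives all variations of the metric gives two orthogonal subspaces of~$\g$, each of dimension at most~$3$. This says little when $\g$ is large. Instead we place the solutions of an overdetermined problem among those of a determined one, a step that resembles Ohst's treatment of Cayley submanifolds with boundary, and then, like Ohst, vary the structure. Here the overdetermined problem describes an instanton together with a surviving obstruction, and the determined one is a Cauchy problem. Its solutions depend on functions of $n-1$ variables, whereas the structure depends on functions of $n$ variables.

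Dimension counts of this kind appear in the work of Sussmann \cite{Sus79} and Sontag \cite{Son92} on universal controls for ordinary differential equations. They also appear in Wendl's proof of Petri's condition for generic Cauchy--Riemann operators \cite{Wen23}.

After the preliminaries in Section~\ref{sec:prelim}, we carry out the count in Section~\ref{sec:local}. The outcome (Propositions~\ref{prop:48} and~\ref{prop:7}) is that, for a generic structure, a surviving obstruction is orthogonal not only to the curvature but to all its covariant derivatives. From this we deduce the next two theorems in Section~\ref{sec:vary48}. All manifolds are connected and oriented.

\begin{theorem}\label{thm:4}
Let $X$ be a closed $4$-manifold, let $G$ be a compact Lie group, and let $P$ be a principal $G$-bundle over~$X$.

Then, for a generic Riemannian metric, every anti-self-dual connection on~$P$ with full holonomy is regular.
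\end{theorem}

\begin{theorem}\label{thm:8}
Let $X$ be a closed $8$-manifold admitting $\Spin(7)$-structures, let $G$ be a compact Lie group, and let $P$ be a principal $G$-bundle over~$X$.

Then, for a generic $\Spin(7)$-structure, every $\Spin(7)$-instanton on~$P$ with full holonomy is regular.
\end{theorem}

So if $G$ is connected and semisimple, these instantons form a smooth moduli space of the expected dimension (possibly empty). Section~\ref{sec:twisted} treats obstructions in other representations, and Section~\ref{sec:vary7} treats dimension~$7$.

\begin{theorem}\label{thm:7}
Let $X$ be a closed $7$-manifold, let $G$ be a compact semisimple Lie group, and let $P$ be a principal $G$-bundle over~$X$.

Then, for a generic coclosed $G_2$-structure whose $4$-form lies in a given cohomology class, every $G_2$-instanton on~$P$ with full holonomy is regular. In particular, it is isolated in the moduli space.
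\end{theorem}

\begin{remarks}\mbox{}
\begin{enumerate}
\item[(i)] There are countably many compact groups and bundles, so one generic structure serves for all of them. In particular, the theorems apply to any instanton with compact holonomy group (semisimple, in dimension~$7$), viewed as a connection on its holonomy bundle.
\item[(ii)] In Theorem~\ref{thm:4}, full holonomy cannot be weakened to `irreducible and non-flat' (Section~\ref{sec:counter}).
\item[(iii)] The structures in Theorems~\ref{thm:8} and~\ref{thm:7} may have torsion. We make no claim about torsion-free structures or about compactness.
\end{enumerate}
\end{remarks}

Section~\ref{sec:examples} contains examples. There we prove the statement of Freed and Uhlenbeck, with irreducibility as the only hypothesis, for $\SU(3)$.

\section{Preliminaries}\label{sec:prelim}

This section fixes notation and collects standard facts (see \cite{DK90,DS11,Joy00,RC98}).

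Let $X$ be a closed manifold of dimension $n\in\{4,7,8\}$. A \emph{structure} on~$X$ is one of the following, and it determines a metric and a subbundle $\Lambda^-\subseteq\Lambda^2T^*X$.
\begin{itemize}
\item For $n=4$, it is a Riemannian metric, and $\Lambda^-$ consists of the anti-self-dual forms.
\item For $n=8$, it is a $\Spin(7)$-structure inducing the given orientation, and $\Lambda^-=\Lambda^2_{21}$.
\item For $n=7$, it is a closed $4$-form $\psi$ in a fixed cohomology class that is the Hodge dual of a $G_2$-structure~$\varphi$ inducing the given orientation. Here $\Lambda^-=\{\alpha:\alpha\wedge\psi=0\}$.
\end{itemize}
In each case there is an $(n-4)$-form $\Omega$ with
\begin{equation}\label{eq:Omega}
*\alpha=\alpha\wedge\Omega\qquad\text{for all }\alpha\in\Lambda^-.
\end{equation}
The space $\cS$ of smooth structures, with the $C^\infty$-topology, is a separable Fr\'echet manifold. A statement holds for a \emph{generic} structure if it holds outside a meagre subset of~$\cS$.

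An \emph{instanton} is a connection~$A$ whose curvature~$F$ is a section of $\Lambda^-\otimes\ad P$. We allow non-compact structure groups in this definition. If $V$ is a representation of~$G$, we write $V$ for the associated bundle as well. For $b\in\Omega^1(V)$, the pair $(A,b)$ is a connection with structure group $G\ltimes V$ and curvature $(F,d_Ab)$.

The holonomy algebras $\hol_p$ form the smallest parallel subbundle of $\ad P$ that contains the values of~$F$ (Ambrose--Singer; see \cite[Chapter~II]{KN63}). Full holonomy is therefore an open condition. In local coordinates, put
\[
\cI_p=\operatorname{span}\{(\nabla_{i_1}\cdots\nabla_{i_m}F_{jk})(p):m\ge0\}\subseteq\hol_p .
\]
This space does not depend on the coordinates.

Let $n\in\{4,8\}$, and let $d_A^+$ be $d_A$ followed by the projection to $\Lambda^2/\Lambda^-$. For an instanton~$A$, the complex
\[
\Omega^0(V)\xrightarrow{d_A}\Omega^1(V)\xrightarrow{d_A^+}\Gamma((\Lambda^2/\Lambda^-)\otimes V)
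\]
is elliptic. We write $H^i_A(V)$ for its cohomology and put $\ind V=\dim H^1_A(V)-\dim H^0_A(V)-\dim H^2_A(V)$. For $n=4$ and an orthogonal representation~$V$,
\begin{equation}\label{eq:index}
\ind V=-2p_1(V)[X]-(1-b_1+b^+)\dim V .
\end{equation}
We call $A$ \emph{regular} if $H^2_A(\ad P)=0$.

The dual of $H^2_A(V)$ consists of the $V^*$-valued bivector densities~$\mu$ that annihilate~$\Lambda^-$ and satisfy $\nabla_i\mu^{ij}=0$. We call such a~$\mu$ a \emph{multiplier}, also when it is defined only on an open set. Multipliers are smooth by elliptic regularity. An infinitesimal variation of the structure moves the subbundle~$\Lambda^-$, and so defines a map $\dot S\colon\Lambda^-\to\Lambda^2/\Lambda^-$. A multiplier for $V=\g$ is \emph{critical} if
\begin{equation}\label{eq:critical}
\ip{\mu,\dot SF}=0\quad\text{at every point and for every variation.}
\end{equation}

For $n=7$, we call $A$ \emph{regular} if every $b\in\Omega^1(\ad P)$ with $d_Ab\wedge\psi=0$ is of the form $d_A\xi$.

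\section{Local Solutions for Generic Structures}\label{sec:local}

Everything in this section is local, and $\g$ is an arbitrary finite-dimensional real Lie algebra. Section~\ref{sec:jets} contains the dimension count, and Section~\ref{sec:curves} recovers $\cI_p$ from the curvature along curves. We combine the two in Section~\ref{sec:48} for $n=4,8$ and in Section~\ref{sec:7} for $n=7$.

\subsection{Counting Jets}\label{sec:jets}

Fix a positively oriented chart $(t,x)=(x^0,x^1,\dots,x^d)$ on $U\subseteq X$, where $d=n-1$. We call the $x$-directions \emph{spatial}. A structure defines a smooth map $u\colon U\to\cO$ into a connected real-analytic manifold, as follows.

For $n=4,8$, the map $u$ is the structure itself, and $\cO$ is $\GL^+(4)/\SO(4)$ or $\GL^+(8)/\Spin(7)$. For $n=7$, write $\psi=\sigma+dt\wedge\rho$ with $\sigma$ and $\rho$ spatial, and put $u=\rho$ and $\cO=\Lambda^3(\R^6)^*$. In each case, a variation of the structure can move the jet of~$u$ at a point in any direction. For $n=7$, adding the exact form $d(\zeta\int\rho'\,dt)$ changes $\rho$ by~$\rho'$ where the cut-off function~$\zeta$ equals~$1$.

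A \emph{local function} $h(u,y)$ is a real-analytic function of finitely many spatial derivatives of~$u$ and of a map~$y$ with values in an open subset of~$\R^D$. Consider a system
\begin{equation}\label{eq:evolution}
\partial_ty=Y(u,\partial_xu,y,\partial_xy)
\end{equation}
with $Y$ real-analytic.

\begin{lemma}\label{lem:jets}
Fix the chart, the system~\eqref{eq:evolution}, and a local function~$h$. Then a generic structure has the following property.

If $y$ is a smooth solution of~\eqref{eq:evolution} on an open set $U'\subseteq U$ and $h(u,y)=0$ on~$U'$, then $h(\tilde u,y)=0$ on~$U'$ for every smooth map $\tilde u\colon U'\to\cO$.
\end{lemma}

\begin{proof}
Suppose that $h$ involves derivatives of order at most~$s$. Choose a countable analytic atlas of~$\cO$. Let $h'$ be a partial derivative of~$h$, of any order $\ge0$, with respect to the variables $\partial_x^\alpha u^i$ in one chart of this atlas. There are countably many such~$h'$.

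Let $J$ be the manifold of $(k+s)$-jets at~$0$ of maps from~$\R^n$ into that chart. Let $J'$ be the manifold of $(k+s)$-jets at~$0$ of initial values $y(0,\cdot)$. If we use \eqref{eq:evolution} to eliminate the $t$-derivatives of~$y$, the $k$-jet of $h'(u,y)$ becomes a smooth map
\[
H\colon J\times J'\to\R^N,\qquad N=\binom{k+n}{n}.
\]
The zeros of~$H$ at which $dH$ is surjective form a manifold~$Z$ of dimension $\dim J+\dim J'-N$. Since $\dim J'=O(k^{n-1})$, we can fix~$k$ so that $\dim Z<\dim J-n$.

For a generic structure, no $(k+s)$-jet of~$u$ at a point of~$U$ lies in the projection of~$Z$ to~$J$. To see this, cover $U$ and~$Z$ by countably many compact sets. For each pair of them, the exceptional structures form a closed set. Through any structure there is a finite-dimensional family~$T$ for which the jet map $T\times U\to J$ is a submersion over the compact subset of~$U$. The fibre product with~$Z$ has dimension less than $\dim T$. So the closed set is nowhere dense by Sard's Theorem.

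Take a structure with this property for every~$h'$, and suppose that the assertion fails at some point. Shrink $U'$ about this point so that $u(U')$ lies in one chart of the atlas. As $h$ is analytic and $\cO$ is connected, some $h'$ does not vanish identically along $(u,y)$. By considering one of least order, we find an $h'$ with $h'(u,y)=0$ on~$U'$ for which the operator
\[
L\theta=\sum_{i,\alpha}\frac{\partial h'}{\partial(\partial_x^\alpha u^i)}(u,y)\,\partial_x^\alpha\theta^i
\]
is not identically zero. Let $s'\le s$ be its order on~$U'$. Take as origin a point~$p$ where its principal part~$L_0$ is non-zero. The jets of $u$ and $y(0,\cdot)$ at~$p$ give a zero of~$H$, and we claim that $dH$ is surjective there.

Vary $u$ by $t^j\theta(x)$, where $\theta$ is a homogeneous polynomial of degree $m+s'$ and $j+m\le k$. Keep the initial values fixed. Then the formal solution of~\eqref{eq:evolution} varies by $O(t^{j+1})$, so $h'$ varies by
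\[
t^j\bigl(L_0\theta+O(|x|^{m+1})\bigr)+O(t^{j+1}).
\]
The map $\theta\mapsto L_0\theta$ is onto the homogeneous polynomials of degree~$m$, because its transpose is multiplication by a non-zero vector of polynomials. Order the monomials $t^jx^\beta$ first by~$j$ and then by~$|\beta|$. Then $dH$ is block triangular with surjective diagonal blocks, which proves the claim. Hence the jet of~$u$ at~$p$ lies in the projection of~$Z$, a contradiction.
\end{proof}

If $h$ depends only on~$y$, let $D_uh$ be the local function obtained from $\partial_th$ by means of~\eqref{eq:evolution}. If $h$ vanishes along a solution, then so does $D_uh$. Applying Lemma~\ref{lem:jets} to~$D_uh$, we get, for a generic structure,
\begin{equation}\label{eq:closure}
h=0\text{ on }U'\quad\Longrightarrow\quad D_{\tilde u}h=0\text{ on }U'\text{ for all }\tilde u .
\end{equation}

Fix a countable family of positively oriented charts whose jets at each point are dense among the jets of all such charts. For example, compose a countable atlas with polynomial maps with rational coefficients. Below we use countably many local functions, so a generic structure satisfies Lemma~\ref{lem:jets} for all of them in every chart of the family. The resulting identities are gauge invariant, and at each point they depend continuously on a finite jet of the chart. So whenever the hypothesis of the lemma holds in all charts, its conclusion does too.

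\subsection{Curvature along Curves}\label{sec:curves}

We write $\nabla_s$ for the covariant derivative along a curve~$\gamma(s)$. The next lemma rests on the linear independence of Chen's iterated integrals \cite{Che57}.

\begin{lemma}\label{lem:curves}
Let $A$ be a connection near~$p$, let $\ell$ be a linear form on $(\ad P)_p$, and let $v\in T_pX$ be non-zero. Suppose that
\[
\ell\bigl(\nabla_s^rF(\gamma',w)\big|_{s=0}\bigr)=0
\]
for all $r\ge0$, all curves with $\gamma(0)=p$ and $\gamma'(0)\in\R_{>0}v$, and all vector fields~$w$ along~$\gamma$. Then $\ell$ vanishes on~$\cI_p$.
\end{lemma}

\begin{proof}
Take coordinates centred at~$p$ and $w=\partial_j$. Let $\tau_s$ be parallel transport along~$\gamma$ back to~$p$. By hypothesis, $\int_0^s\ell(\tau_sF(\gamma',\partial_j))\,ds$ has zero Taylor series at $s=0$. Iterating the formula $\frac{d}{ds}\tau_s\xi=\dot\gamma^i\,\tau_s\nabla_i\xi$ shows that this Taylor series is that of $\sum_{m\ge1}f_m$, where
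\[
f_m(s)=\sum_{i_1,\dots,i_m}c_{i_1\dots i_m}\int_{0<s_1<\dots<s_m<s}\dot\gamma^{i_1}(s_1)\cdots\dot\gamma^{i_m}(s_m)\,ds_1\cdots ds_m
\]
and $c_{i_1\dots i_m}=\ell\bigl((\nabla_{i_1}\cdots\nabla_{i_{m-1}}F_{i_mj})(p)\bigr)$.

The term $f_m$ is $O(s^m)$, and it is multiplied by $\varepsilon^m$ when $\gamma$ is replaced by~$\varepsilon\gamma$. So each $f_m$ has zero Taylor series. If $\gamma$ is a polynomial, then so is~$f_m$, and hence $f_m(1)=0$.

Polynomials $\gamma'$ with $\gamma'(0)=v$ are dense in $L^1([0,1],\R^n)$. So $f_m(1)=0$ also for the broken line with consecutive sides $\lambda_1\partial_{i_1},\dots,\lambda_m\partial_{i_m}$. The coefficient of $\lambda_1\cdots\lambda_m$ in this identity is $c_{i_1\dots i_m}$.
\end{proof}

\subsection{Dimensions Four and Eight}\label{sec:48}

\begin{proposition}\label{prop:48}
Let $n\in\{4,8\}$, and let $\g$ be a Lie algebra. Then a generic structure has the following property.

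If $A$ is a $\g$-instanton on an open subset of~$X$ and $\mu$ is a critical multiplier for~$A$, then the components of $\mu_p$ vanish on~$\cI_p$ at every point~$p$.
\end{proposition}

\begin{proof}
The bundle $\Lambda^-$ has rank $\binom d2$ and contains no non-zero decomposable form. So in any chart it is the graph
\[
F_{0k}=\tfrac12M_k^{ab}F_{ab}
\]
of a linear map $M=M(u)$ that depends analytically on $u\in\cO$. The indices $a,b,c,k$ are spatial.

\begin{lemma}\label{lem:span}
The differences $M(u)-M(u')$ span the space of all tensors $M_k^{ab}$ that are skew in $a,b$. Hence so do the values of~$M$, and so do the images of~$dM$.
\end{lemma}

\begin{proof}
The span is invariant under $\GL^+(d)$. The whole space is the sum of two irreducible representations, the trace-free tensors and the tensors $v^a\delta_k^b-v^b\delta_k^a$. Replacing $\partial_0$ by $\partial_0+v^a\partial_a$ adds the latter tensor to~$M$. Rescaling~$t$ multiplies $M$ by any positive constant. For the standard structure, $M$ is non-zero and totally skew, and hence trace-free. So the span contains both summands.
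\end{proof}

Work locally in a gauge with $A_0=0$, and put $\pi^k=\mu^{0k}$. Since $\mu$ annihilates~$\Lambda^-$, we have $\mu^{ab}=-M_k^{ab}\pi^k$. So $y=(A_k,\pi^k)$ solves
\begin{equation}\label{eq:ham}
\partial_tA_k=\tfrac12M_k^{ab}F_{ab},\qquad\partial_t\pi^b=\nabla_a(M_k^{ab}\pi^k),
\end{equation}
which has the form~\eqref{eq:evolution}.

Condition~\eqref{eq:critical} says that $\ip{\pi^k,\dot M_k^{ab}F_{ab}}=0$ for every $\dot M$ in the image of~$dM_u$. This image is spanned by the action of a basis of $\mathfrak{gl}(n)$, so the condition is the vanishing of finitely many local functions. By Lemma~\ref{lem:jets}, it holds with $u$ replaced by any point of~$\cO$. Then Lemma~\ref{lem:span} gives
\begin{equation}\label{eq:base}
\ip{\pi^k,F_{ab}}=0\qquad\text{for all }k,a,b.
\end{equation}

We claim that
\begin{equation}\label{eq:hr}
h_r:=\ip{\pi^3,\nabla_1^rF_{12}}=0\qquad\text{for all }r\ge0.
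\end{equation}
The case $r=0$ is part of~\eqref{eq:base}. Suppose that $h_r=0$. By~\eqref{eq:closure}, $D_{\tilde u}h_r=0$ for all constant~$\tilde u$. This expression is linear in the constant tensor $M(\tilde u)$. So, by Lemma~\ref{lem:span}, the variation of~$h_r$ under the right-hand side of~\eqref{eq:ham} vanishes for \emph{every} constant tensor~$M$.

Take $M_3^{13}=-M_3^{31}=1$, with all other entries zero. Then $A_1$ and $A_2$ do not vary, so neither does $\nabla_1^rF_{12}$. The variation of $\pi^3$ is $\nabla_1\pi^3$. Thus $\ip{\nabla_1\pi^3,\nabla_1^rF_{12}}=0$. Subtracting this from $\partial_1h_r=0$ gives $h_{r+1}=0$, which proves~\eqref{eq:hr}.

Now let $\xi,\eta\in T_p^*X$ be independent, and put $\ell=\mu_p(\xi,\eta)$. As $n\ge4$, there are independent vectors $v,w_0\in\ker\xi\cap\ker\eta$. Let $\gamma$ be a curve through~$p$ with $\gamma'(0)\in\R_{>0}v$, and let $w$ be a vector field along it with $w(0)=w_0$. There is a positively oriented chart in which $\gamma$ is the $x^1$-axis, $\partial_2=w$ along~$\gamma$, and $dx^0=\pm\xi$, $dx^3=\eta$ at~$p$. So \eqref{eq:hr} shows that $\ell(\nabla_s^rF(\gamma',w))=0$ at $s=0$ for all~$r$.

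Apply this to $w$ and to $w+sw_1$, where $w_1$ is any vector field along~$\gamma$, and subtract. This gives the same identities for~$w_1$. So $\ell$ vanishes on~$\cI_p$ by Lemma~\ref{lem:curves}.
\end{proof}

\subsection{Dimension Seven}\label{sec:7}

Here only exact variations of~$\psi$ are allowed, so there is less freedom. We make up for this by adapting the hypersurface $t=0$ to the vectors under consideration.

\begin{proposition}\label{prop:7}
Let $n=7$, and let $\g$ be a Lie algebra with an invariant symmetric bilinear form $\ip{\cdot,\cdot}$. Then a generic structure has the following property.

If $A$ is a $\g$-instanton on an open subset of~$X$ with $\ip{F\wedge F}=0$, then $\ip{\cdot,\cdot}$ vanishes on $\cI_p\times\cI_p$ at every point~$p$.
\end{proposition}

\begin{proof}
In a gauge with $A_0=0$, write $F=B+dt\wedge E$ with $B$ spatial and $E=\partial_tA$. The equations $d\psi=0$ and $F\wedge\psi=0$ give
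\[
\partial_t\sigma=d_x\rho,\qquad E\wedge\sigma=-B\wedge\rho .
\]
On a slice $t=\mathrm{const}$ with unit normal~$\nu$, we have $\sigma=\frac12\omega^2$, where $\omega$ is the restriction of $\iota_\nu\varphi$. This form is non-degenerate, so the second equation determines~$E$. Thus $y=(\sigma,A)$ solves a system of the form~\eqref{eq:evolution}.

Define a trivector $R$ by $\beta\wedge\rho=R(\beta)\,\omega^3/6$ for spatial $3$-forms~$\beta$. Then $E(e)=R(\iota_e\omega\wedge B)$. Every spatial trivector field arises in this way from some~$\tilde\rho$. We write $\delta A$ for the resulting value of~$E$. If $R=v_1\wedge v_2\wedge v_3$, then
\begin{equation}\label{eq:deltaA}
\delta A(e)=\omega(e,v_1)F(v_2,v_3)+\omega(e,v_2)F(v_3,v_1)+\omega(e,v_3)F(v_1,v_2).
\end{equation}
Note that $\omega(v_1,v_2)=g(\nu,v_1\times v_2)$, where $\times$ is the cross product of~$\varphi$. So any three independent vectors span a Lagrangian subspace of some hyperplane: take $\nu$ orthogonal to the three vectors and to their three cross products.

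We prove the following statement by induction on~$r$.
\begin{itemize}
\item[$(S_r)$] For every curve~$\gamma$, every vector field~$w$ and bivector field~$\beta$ along~$\gamma$, and every $j\le r$, we have $\ip{\nabla_s^jF(\gamma',w),F(\beta)}=0$.
\end{itemize}

\emph{The case $r=0$.} The $dt$-component of $\ip{F\wedge F}=0$ is $\ip{E\wedge B}=0$. By Lemma~\ref{lem:jets}, $\ip{\delta A\wedge B}=0$ for every~$R$. Let $v_1,v_2,v_3$ be independent vectors at~$p$, and choose the slice so that they span a Lagrangian subspace. Take $R=v_1\wedge v_2\wedge v_3$, and choose $e$ with $\omega(e,v_1)=\omega(e,v_2)=0$ and $\omega(e,v_3)=1$. Evaluating on $(e,v_1,v_2)$ gives $\ip{F(v_1,v_2),F(v_1,v_2)}=0$. By polarisation, the $4$-tensor $\ip{F,F}$ is totally skew. It is therefore a multiple of $\ip{F\wedge F}=0$. This proves $(S_0)$.

Now assume $(S_r)$. Differentiating it along~$\gamma$ gives
\begin{equation}\label{eq:parts}
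\ip{\nabla_s^iF(\gamma',w),\nabla_s^jF(\beta)}=
\begin{cases}
0&\text{if }i+j\le r,\\
(-1)^j\,T(w,\beta)&\text{if }i+j=r+1,
\end{cases}
\end{equation}
where $T(w,\beta)=\ip{\nabla_s^{r+1}F(\gamma',w),F(\beta)}$. By $(S_r)$, the value of $T$ at $p=\gamma(0)$ depends on $w$ and~$\beta$ only through their values at~$p$. We have to show that it is zero. By continuity, we may assume that $\gamma'(0)\ne0$ and that the vectors chosen below are in general position.

\emph{Step 1: $T(w,\gamma'\wedge v)=0$ for all $v,w\in T_pX$.} Choose a slice that contains~$\gamma$ and in which $\gamma'(0),v,w$ span a Lagrangian subspace. Extend $v$ and~$w$ along~$\gamma$ so that $\gamma',v,w$ continue to do so. Choose $e$ along~$\gamma$, tangent to the slice, with $\omega(e,\gamma')=\omega(e,v)=0$ and $\omega(e,w)=1$. Take coordinates in which $\gamma$ is the $x^1$-axis and $\partial_2=w$, $\partial_3=e$ along~$\gamma$.

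The local function $h=\ip{\nabla_1^rF_{12},F_{13}}$ vanishes in every chart by $(S_r)$. Apply \eqref{eq:closure} with a trivector field~$R$ that equals $\gamma'\wedge v\wedge w$ along~$\gamma$. By~\eqref{eq:deltaA}, $\delta A_3=F(\gamma',v)$ along~$\gamma$. Moreover, $\delta A_1$ and $\delta A_2$ are linear combinations of components of~$F$ with coefficients that vanish on~$\gamma$. Hence the operator $\nabla_1$ does not vary along~$\gamma$. Since $\delta F_{ab}=\nabla_a\delta A_b-\nabla_b\delta A_a$, there are bivector fields $\beta_1,\beta_2$ along~$\gamma$ with
\[
\delta F_{12}=F(\beta_1),\qquad\delta F_{13}=\nabla_sF(\gamma',v)+F(\beta_2).
\]
Therefore,
\begin{align*}
0&=\ip{\nabla_s^rF(\beta_1),F(\gamma',e)}+\ip{\nabla_s^rF(\gamma',w),\nabla_sF(\gamma',v)+F(\beta_2)}\\
&=-T(w,\gamma'\wedge v)
\end{align*}
by~\eqref{eq:parts}.

\emph{Step 2: $T(w,e\wedge e')=0$ for all $w,e,e'\in T_pX$.} Put $v=\gamma'(0)$. Choose a slice containing~$\gamma$ whose normal at~$p$ is orthogonal to the six vectors $v$, $w$, $e$, $e'$, $v\times e$, $v\times e'$. Then $\omega(v,e)=\omega(v,e')=0$. Choose a spatial vector~$z$ with $\omega(v,z)=1$. Take coordinates centred at~$p$ in which $\gamma$ is the $x^1$-axis and $\partial_2=w$ at~$p$.

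The local function $h=\ip{\nabla_1^{r+1}F_{12},F_{13}}$ vanishes in every chart by Step~1. Apply \eqref{eq:closure} with $R=x^3\,z\wedge e\wedge e'$. Then $\delta A=0$ on $\{x^3=0\}$, so $\nabla_1^{r+1}F_{12}$ does not vary there. At~$p$, we have $\delta F_{13}=-\partial_3\delta A_1=-F(e,e')$ by~\eqref{eq:deltaA}. So $T(w,e\wedge e')=0$, which proves $(S_{r+1})$.

Now Lemma~\ref{lem:curves}, with $\ell=\ip{\cdot,F_p(\beta)}$, shows that the components of~$F$ are orthogonal to~$\cI_p$ at every point. Repeated differentiation shows that the same is true of all their covariant derivatives.
\end{proof}

\section{Instantons on Closed Manifolds}\label{sec:global}

We now pass from local to global statements. In Section~\ref{sec:uc} we show that $\cI_p$ is the whole holonomy algebra for most~$p$. The remaining sections combine this with Sard's Theorem.

\subsection{Unique Continuation for the Holonomy Algebra}\label{sec:uc}

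For reducible $\SU(2)$-instantons, a statement of the following type is \cite[Lemma~4.3.21]{DK90}. Our proof couples a Carleman estimate to an ordinary differential inequality, as in \cite{Biq08,Kot10}.

\begin{lemma}\label{lem:uc}
Let $A$ be an instanton on~$X$, for any structure and any Lie group. Then $\cI_p=\hol_p$ for all $p$ in a dense open subset of~$X$.
\end{lemma}

\begin{proof}
Let $\mathfrak k_p$ be the holonomy algebra of a sufficiently small ball about~$p$, and let $r_0$ be less than the injectivity radius. We first show that $\mathfrak k_p$ is also the holonomy algebra of the ball of radius~$r_0$.

Use normal coordinates and the radial gauge on this ball, so that
\begin{equation}\label{eq:radial}
QA_j+A_j=x^iF_{ij},\qquad Q=x^i\partial_i .
\end{equation}
Let $a$ and $f$ be the images of $A$ and~$F$ in $\g/\mathfrak k_p$. They vanish near the centre. The Bianchi identity and \eqref{eq:Omega} give $d_A{*F}=F\wedge d\Omega$. By the Weitzenb\"ock formula, the scalar Laplacian of~$F_{ij}$ is therefore a linear combination, with smooth coefficients, of components of $A$, $\partial A$, $F$, $\partial F$ and their iterated brackets. As $\mathfrak k_p$ is a subalgebra, this and \eqref{eq:radial} give
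\begin{equation}\label{eq:ineq}
|\Delta f|+|Qa|+|Q\partial a|\le C(|f|+|\partial f|+|a|+|\partial a|).
\end{equation}

Suppose that the support of $(a,f)$ is non-empty, and let $z$ be a point of it with $|z|$ least. Put $\phi=\exp(-\lambda|x|^2-\lambda|x-z|^2)$. On the support, $\phi$ has a strict maximum at~$z$, and $Q\phi(z)\ne0$. Write $\|v\|_\tau=\|e^{\tau\phi}v\|_{L^2}$. Fix $\lambda$ large. Then, for $v$ supported in a small neighbourhood of~$z$ and $\tau$ large,
\[
\tau^3\|v\|_\tau^2+\tau\|\partial v\|_\tau^2\le C\|\Delta v\|_\tau^2,\qquad\tau^2\|v\|_\tau^2\le C\|Qv\|_\tau^2 .
\]
The first inequality is the Carleman estimate for second-order elliptic operators with real coefficients \cite[Sections~8.3 and~8.6]{Hor63}. The second follows by integrating $e^{2\tau\phi}Q(v^2)$ by parts.

Let $\zeta$ be a cut-off function that equals~$1$ near~$z$. Apply the first inequality to~$\zeta f$ and the second to $\zeta a$ and $\zeta\partial a$. For large~$\tau$, the right-hand side of~\eqref{eq:ineq} can be absorbed, and we get
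\[
\|\zeta f\|_\tau^2+\|\zeta a\|_\tau^2\le Ce^{2\tau(\phi(z)-\varepsilon)}
\]
for some $\varepsilon>0$. Letting $\tau\to\infty$ shows that $a$ and $f$ vanish near~$z$, a contradiction. So $A$ takes values in~$\mathfrak k_p$ on the whole ball.

If $q$ lies in this ball, it follows that $\mathfrak k_q$ is contained in the parallel transport of~$\mathfrak k_p$. By symmetry, the two are equal. So the $\mathfrak k_p$ form a parallel subbundle containing the values of~$F$, and hence $\mathfrak k_p=\hol_p$.

Finally, $\dim\cI_p$ is bounded and lower semicontinuous, so it is locally constant on a dense open set. There the $\cI_p$ form a parallel subbundle containing the values of~$F$. Hence $\cI_p\supseteq\mathfrak k_p=\hol_p$ on this set.
\end{proof}

\begin{lemma}\label{lem:affine}
Let $G$ be compact and semisimple, let $V$ be a representation in which $\g$ annihilates no non-zero vector, let $A$ have full holonomy, and let $b\in\Omega^1(V)$. Then the holonomy algebra $\mathfrak l\subseteq\g\ltimes V$ of $(A,b)$ projects onto~$\g$. If $\mathfrak l\cap V=0$, then $b=d_A\xi$ for some $\xi\in\Omega^0(V)$.
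\end{lemma}

\begin{proof}
The holonomy group of $(A,b)$ projects onto that of~$A$, which gives the first statement. If $\mathfrak l\cap V=0$, then $\mathfrak l$ is the graph of a cocycle $\g\to V$. By Whitehead's Lemma, $\mathfrak l$ fixes a point of the affine space~$V$. This point is unique by the hypothesis on~$V$. The holonomy group normalises~$\mathfrak l$, so it fixes the same point. The corresponding parallel section~$\xi'$ of the affine bundle satisfies $d_A\xi'+b=0$.
\end{proof}

\subsection{Varying the Metric or the Spin(7)-Structure}\label{sec:vary48}

The surjectivity needed for the Sard--Smale Theorem \cite{Sma65} will only be known at generic structures. We therefore use the following form of that theorem.

\begin{lemma}\label{lem:sard}
Let $f(S,z)$ be a map into a Banach space, where $S$ ranges over an open subset of~$\cS$ and $z$ over an open subset of a separable Banach space. Suppose that $f$ is smooth with respect to~$z$ and some $C^l$-norm of~$S$, and that each $f(S,\cdot)$ is Fredholm.

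Then, for generic~$S$, the partial derivative $d_zf$ is surjective at every zero $(S,z)$ at which the full derivative~$df$ is surjective.
\end{lemma}

\begin{proof}
Let $(S_0,z_0)$ be a zero at which $df$ is surjective, and work in a chart of~$\cS$. There is a finite-dimensional space~$T$ of variations of~$S$ whose image under~$df$, together with that of~$d_zf$, spans the target. This remains true near $(S_0,z_0)$.

By the Implicit Function Theorem, the nearby zeros lie in a graph over a neighbourhood of $(S_0,0)$ in $\cS\times\ker d_zf$. Restrict to a small compact ball in $\ker d_zf$. Then the structures having a zero at which $d_zf$ is not surjective form a relatively closed set. By Sard's Theorem, this set meets each $S+T$ in a null set, so it is nowhere dense. Countably many such neighbourhoods cover the zeros at which $df$ is surjective.
\end{proof}

In each of the next three proofs, we fix a structure~$S_0$ and an instanton~$A_0$ for it with full holonomy. By separability, it suffices to consider pairs $(S,A)$ near $(S_0,A_0)$, and these have full holonomy too. We use Sobolev spaces of a fixed large order and take adjoints with respect to the metric of~$S_0$. After a gauge transformation, $A=A_0+a$ with $a$ small and $d_{A_0}^*a=0$. The space of all $1$-forms is the sum of this slice and the image of~$d_A$. Instantons in the slice are smooth by elliptic regularity.

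\begin{proof}[Proof of Theorems~\ref{thm:4} and~\ref{thm:8}]
Identify the bundles $\Lambda^2/\Lambda^-$ for $S$ near~$S_0$. Let $f(S,a)$ be the class of~$F_A$ in $(\Lambda^2/\Lambda^-)\otimes\ad P$, with $a$ in the slice. Then $f(S,\cdot)$ is Fredholm. At a zero, $d_af$ has the same image as~$d_A^+$, because $d_A^+d_A=0$. So $d_af$ is surjective if and only if $A$ is regular.

Suppose that $S$ has the property in Proposition~\ref{prop:48}, and let $(S,a)$ be a zero. An element~$\mu$ of the annihilator of the image of~$df$ is a multiplier. It also annihilates all variations of~$S$, so it is critical. By Proposition~\ref{prop:48} and Lemma~\ref{lem:uc}, the components of~$\mu_p$ vanish on $\hol_p=(\ad P)_p$ for a dense set of~$p$. So $\mu=0$, and $df$ is surjective. Now apply Lemma~\ref{lem:sard}.
\end{proof}

\subsection{Obstructions in Other Representations}\label{sec:twisted}

Suppose that an instanton reduces to a subgroup. Then part of its obstruction space lies in the complement of the holonomy algebra. The next theorem deals with this part. It plays the role that equivariant Brill--Noether theory plays for multiply covered holomorphic curves \cite{DW23,Wen23}.

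\begin{theorem}\label{thm:twisted}
Let $n\in\{4,8\}$, let $G$ be compact, connected, and semisimple, let $P$ be a principal $G$-bundle over~$X$, and let $V$ be a non-trivial irreducible real representation with $\ind V\ge\ind\ad P$.

Then, for a generic structure, $H^2_A(V)=0$ for every instanton~$A$ on~$P$ with full holonomy.
\end{theorem}

\begin{proof}
Identify $V$ with~$V^*$. Let $\chi\ne0$ be a $V$-valued bivector density that annihilates~$\Lambda^-$, and let $\xi\in\Omega^0(V)$. As before, we identify the relevant bundles for $S$ near~$S_0$. Let $f(S,a,\chi,\xi)$ be the pair consisting of the class of~$F_A$ modulo~$\Lambda^-$ and the linear form
\[
b\longmapsto\int_X\ip{\chi,d_Ab}+\ip{d_A\xi,b}\qquad\text{on }\Omega^1(V).
\]
At a zero, taking $b=d_A\xi$ shows that $\xi$ is parallel, and hence zero. So the zeros are the instantons together with a non-zero multiplier~$\chi$ for~$V$.

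The map $f(S,\cdot)$ is Fredholm of index $\ind\ad P-\ind V\le0$. At a zero, its derivative has $(0,\chi,0)$ in its kernel, so it cannot be surjective. By Lemma~\ref{lem:sard}, it is therefore enough to show that the full derivative~$df$ is surjective at every zero, provided $S$ has the property in Proposition~\ref{prop:48} for the Lie algebra $\g\ltimes V$.

Let $(\mu,b)$ annihilate the image of~$df$. Varying $\chi$ and~$\xi$ gives $d_A^+b=0$ and $d_A^*b=0$. So $(A,b)$ is an instanton for $G\ltimes V$. For $\xi=0$, the pairing of $f$ with $(\mu,b)$ is
\[
\int_X\ip{\mu,F_A}+\ip{\chi,d_Ab},
\]
that is, the pairing of $(\mu,\chi)$ with the curvature of $(A,b)$. This integral is stationary in~$b$, because $\chi$ is a multiplier. It is stationary in~$A$ along the slice. It is also stationary along the gauge orbit of~$A$, since such a variation can be compensated by rotating~$\chi$. So $(\mu,\chi)$ is a multiplier for $(A,b)$. Varying~$S$ shows that it is critical.

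By Proposition~\ref{prop:48} and Lemma~\ref{lem:uc}, $(\mu,\chi)$ vanishes on the holonomy algebra~$\mathfrak l$ of $(A,b)$. The space $\mathfrak l\cap V$ is a $\g$-submodule of~$V$, and it is not all of~$V$ because $\chi\ne0$. So it is zero, and $b$ is exact by Lemma~\ref{lem:affine}. As $d_A^*b=0$, we get $b=0$. Then $\mathfrak l=\g$, and so $\mu=0$.
\end{proof}

\subsection{Varying the $G_2$-Structure}\label{sec:vary7}

\begin{proof}[Proof of Theorem~\ref{thm:7}]
For $a$ in the slice and $\xi\in\Omega^0(\ad P)$, put
\[
f(\psi,a,\xi)=F_A\wedge\psi+*d_A\xi,
\]
where $*$ is the Hodge star of~$S_0$. At a zero, applying $d_A$ gives $d_A^*d_A\xi=0$. So $\xi$ is parallel, and hence zero, as $A$ has full holonomy and $\g$ is semisimple. Thus the zeros are the instantons.

Together with the slice condition, the linearisation at $(S_0,A_0)$ is a self-adjoint elliptic operator. So $f(\psi,\cdot)$ is Fredholm of index~$0$. Fix an invariant inner product on~$\g$. At a zero, the annihilator of the image of $d_{(a,\xi)}f$ is
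\[
\{b\in\Omega^1(\ad P):d_Ab\wedge\psi=0,\ d_A^*b=0\}.
\]
This space is zero if and only if $A$ is regular. In that case the zero is isolated, because the index is~$0$.

Give $\g\ltimes\g$ the invariant form
\[
\ip{(x,y),(x',y')}=\ip{x,y'}+\ip{y,x'},
\]
and suppose that $\psi$ has the property in Proposition~\ref{prop:7} for this Lie algebra. Let $b$ annihilate the image of the full derivative~$df$. Then $\int_X\ip{b\wedge F_A}\wedge d\kappa=0$ for all $\kappa\in\Omega^3(X)$. Hence
\[
\ip{d_Ab\wedge F_A}=d\ip{b\wedge F_A}=0 .
\]
So $(A,b)$ is an instanton that satisfies the hypothesis of Proposition~\ref{prop:7}. By Lemma~\ref{lem:uc}, its holonomy algebra~$\mathfrak l$ is isotropic.

Since $\mathfrak l$ projects onto~$\g$, an element $(0,y)\in\mathfrak l$ satisfies $\ip{x,y}=0$ for all $x\in\g$, so $y=0$. By Lemma~\ref{lem:affine}, $b$ is exact, and hence zero. Thus $df$ is surjective, and Lemma~\ref{lem:sard} completes the proof.
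\end{proof}

\section{Examples}\label{sec:examples}

We call a connection \emph{irreducible} if $\ad P$ has no non-zero parallel section. In Section~\ref{sec:su3} we give cases where irreducibility is enough for generic regularity, and in Section~\ref{sec:counter} a case where it is not.

\subsection{Structure Groups SU(2) and SU(3)}\label{sec:su3}

Let $X$ be simply connected, and let $G$ be semisimple. The holonomy algebra of an irreducible connection has trivial centraliser in~$\g$, so it is semisimple. For $G=\SU(2)$ or $\SO(3)$, this means full holonomy. So Theorems~\ref{thm:8} and~\ref{thm:7} apply to all irreducible instantons with these groups.

\begin{corollary}
Let $X$ be a closed, simply connected $4$-manifold, and let $P$ be a principal bundle over~$X$ with group $\SU(3)$ or $\mathrm{PU}(3)$.

Then, for a generic metric, every irreducible anti-self-dual connection on~$P$ is regular.
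\end{corollary}

\begin{proof}
Up to conjugacy, the subalgebras of $\mathfrak{su}(3)$ with trivial centraliser are $\mathfrak{su}(3)$ and $\mathfrak{so}(3)$. Theorem~\ref{thm:4} covers the first case.

In the second case, $A$ reduces to one of countably many $\SO(3)$-bundles~$P'$, on which it has full holonomy. We have $\ad P=\ad P'\oplus V$, where $V$ is the irreducible $5$-dimensional representation. Theorem~\ref{thm:4}, applied to~$P'$, gives $H^2_A(\ad P')=0$, and hence $\ind\ad P'\ge0$. The positive weights of~$V$ are $1$ and~$2$, so $p_1(V)=5\,p_1(\ad P')$. Then \eqref{eq:index} gives
\[
\ind V=5\ind\ad P'+10(1+b^+)>\ind\ad P' .
\]
So $H^2_A(V)=0$ by Theorem~\ref{thm:twisted}.
\end{proof}

We do not know whether this corollary holds for $\SU(N)$ with $N\ge4$. For the subgroup $\mathrm{Sp}(2)\subseteq\SU(4)$, the index inequality in Theorem~\ref{thm:twisted} can fail.

\subsection{An Irreducible Instanton that is Not Regular}\label{sec:counter}

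Let $X$ be a closed $4$-manifold with $b^+>0$ whose fundamental group is the quaternion group $Q_8\subseteq\SU(2)$, and give $X$ a generic metric. By Taubes' theorem \cite{Tau84}, every $\SU(2)$-bundle with sufficiently large second Chern number carries an instanton~$A_1$.

This instanton has full holonomy. Otherwise, since it is not flat, its holonomy group would be compact and $1$-dimensional. The adjoint bundle of this group is a flat real line bundle. By~\eqref{eq:index}, its $H^2$ has dimension $b^+$ or $1+b^+$, which contradicts Theorem~\ref{thm:4}.

Let $A_2$ be the flat $\SU(2)$-connection with holonomy~$Q_8$, and let $A=A_1\otimes A_2$. The holonomy group $\SU(2)\times Q_8$ acts irreducibly on $\mathbb C^2\otimes\mathbb C^2$. So $A$ is an irreducible, non-flat $\SU(4)$-instanton. Its adjoint bundle contains that of~$A_2$ as a parallel summand. This summand has $H^0=0$ and index $-3(1+b^+)<0$, so $A$ is not regular.

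\end{document}
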